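\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\adj}{{\rm adj}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\pf}{\noindent{\sl Proof }}
\newcommand{\eop}{$\diamondsuit$\par\medskip}
\begin{document}
\title{On a polynomial bound for the cyclotomic $\lambda$-invariants of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $p\geq 5$ be prime and let $L(T)\in\Z_p[[T]]$ be the power series of a $p$-adic L-function. When $L\not\equiv0\pmod p$, that is when $\mu(L)=0$, the order of $L$ modulo $p$ at $T=0$ is the invariant $\lambda(L)$. How large can it be in terms of $p$? For the Kubota-Leopoldt series of $\Q(\zeta_p)$, Ferrero and Washington proved that $\mu=0$ (\cite{FW}), and one expects $\lambda<p$ (see \cite{AN1}). The published bounds are still of the shape $p^{c\varphi(p-1)}$ (\cite{AN2}, \cite{JL}).

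The same question arises for an elliptic curve $E/\Q$. After work of Chakravarthy giving $\mu\leq1$, Geng and Zhai recently proved Greenberg's conjecture $\mu=0$ for all large $p$, together with a bound:
$$\lambda<\exp(p^b)$$
for some $b<1$ (\cite{GZ}). Pa\c sol and \c Turca\c s then showed that $b=0.63$ is admissible, and $b=0.41$ if $E$ has complex multiplication (\cite{PT}). A polynomial bound was known for the analytic rank in the cyclotomic tower (\cite{CH}), which accounts only for the zeros of $L$ at characters of finite order.

We prove here that there is an absolute constant $C$ such that, for every $E/\Q$ and all sufficiently large $p$ (Corollary \ref{main}):
$$\lambda<p^{C}.$$
This holds at ordinary and supersingular primes, for the $p$-adic L-functions and for the Selmer groups. It follows from a statement about all newforms of weight two and all tame characters (Theorem \ref{orbit}). We have not computed $C$, and we obtain nothing new for $\Q(\zeta_p)$.

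As in \cite{GZ}, we use moments to find a sum of modular symbols of denominator $p^n$ which is non-zero and too small to be divisible by $p$. In \cite{GZ} and \cite{PT} the second moment is estimated by a sieve which saves a power of $\log p^n$, and this forces $n$ to grow like a power of $p$. The same correlations are the subject of the unipotent mixing conjecture (\cite{BM}, \cite{AS}). We save a power of $p^n$ in them, uniformly in $p$ (Theorem \ref{mixing}), so that $n$ can be kept bounded. The proof of this estimate borrows Ratner's idea that nearby orbits drift apart in a unipotent direction, and the flattening method of Bourgain and Gamburd (\cite{BG}). For real unipotent flows, power savings are due to Lindenstrauss, Mohammadi and Wang (\cite{LMW}).

\section{Notations}

Set $e(z)=e^{2\pi iz}$. Let $g=\sum a_me(mz)$ be a newform of weight two, level $N$ and character $\psi$. We have $|a_m|\leq d(m)\sqrt m$, where $d$ is the divisor function. We always suppose that $p>N$ and $p\geq5$. We set $q=p^n$, and $\mu_{p-1}\subset\Z_p^*$ is the group of roots of unity. For $\eta\in\Z_p^*$ and $y>0$, set:
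$$\hgt(\eta)=\min\{\max(|r|,|s|)\mid (r,s)\in\Z^2\setminus\{0\},\ r\equiv\eta s\ ({\rm mod}\ q)\},$$
$$F_y(a)=y\,g(a/q+iy),\qquad C(\eta,y)=\frac1q\sum_{a\bmod q}F_y(\eta a)\overline{F_y(a)}.$$

Let $h$ be a real $2\times2$ matrix of positive determinant, with bottom row $(c,d)$. We write $\|h\|$ for the largest absolute value of an entry, divided by $\sqrt{\det h}$, and we set:
$$\phi(h)=\det(h)\,(ci+d)^{-2}g(hi).$$
This function is invariant under scalars, and under $\Gamma_1(N)$ on the left. Moreover $\phi$ and its first derivatives under right translation are $O(N^{O(1)})$, with absolute constants. Indeed, each coset of $\Gamma_1(N)$ in $\SL_2(\Z)$ contains a $\gamma$ with entries $O(N^{O(1)})$. The function $g|\gamma$ is a power series in $e(z/N)$ without constant term, and it is $O(N^{O(1)})$ on ${\rm Im}\,z=1/2$ by the bound for $a_m$. Cauchy's inequalities then give the claim.

For $t\geq1$, let $P_t$ be the projective line over $\Z/p^t$. Its points are row vectors, and $L^2(P_t)$ is formed with the uniform probability measure. The group $\GL_2(\Z_p)$ acts unitarily by $(ku)(x)=u(xk)$.

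A {\sl matrix of} $x\in P_t$ is an integer matrix $M$ of determinant $p^t$ whose rows generate $\Lambda_x=\Z x+p^t\Z^2$ and whose first column is congruent to $\binom10$ modulo $N$. It exists, and it is unique up to $\Gamma_1(N)$ on the left. We can thus define:
$$u_{t,h}(x)=\phi(Mh).$$
Note that $F_y(a)=u_{n,h}((1:a))$ for $h={\rm diag}(qy,1)$.

Set $G_t=\SL_2(\Z/p^t)$, and let $G^{(j)}$ be the kernel of $G_t\to G_j$. For a column vector $c$ with entries $c_1,c_2$, set $c^\perp=(-c_2,c_1)$. Let:
$$U_t=\{1+w\,cc^\perp\mid w\in\Z/p^t,\ c\not\equiv0\ ({\rm mod}\ p)\}\subset G_t.$$

In sections 2 and 3 we work along a sequence of data for which $n\to\infty$, where $p$ and $g$ may vary. We write $A\la B$ when $A\leq q^{o(1)}B$ along this sequence, uniformly in any remaining variable. In particular $p$, $n$, $N$ and $\sup|\phi|$ are $\la1$.

\section{Measures on $\SL_2(\Z/p^t)$}

For a probability measure $\nu$ on a finite group, set $\|\nu\|^2=\sum\nu(x)^2$ and $\check\nu(x)=\nu(x^{-1})$. A $K$-approximate subgroup is a symmetric set $H\ni1$ such that $H^2$ is covered by $K$ translates of $H$. It satisfies $|H^m|\leq K^{m-1}|H|$.

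We use the weighted Balog-Szemer\'edi-Gowers theorem (\cite{TAO}, Chapter 4). It states that if $\nu$ is symmetric, $K\geq2$ and $\|\nu*\nu\|\geq\|\nu\|/K$, then there are a $K^{O(1)}$-approximate subgroup $H$ and an element $x$ such that $|H|\leq K^{O(1)}\|\nu\|^{-2}$ and $\nu(xH)\geq K^{-O(1)}$. The constants are absolute.

\begin{Lemma}\label{bracket}
Let ${\cal A},{\cal B}$ be subsets of $\mathfrak{sl}_2(\Z/p^r)$ of densities $\alpha,\beta$. The brackets $[A,B]$, $A\in{\cal A}$, $B\in{\cal B}$, form a set of density at least $(\alpha\beta)^2/2$.
\end{Lemma}
\pf First take $A,B$ uniform in $\mathfrak{sl}_2(\Z/p^r)$. If $Z$ has additive order $p^i$, the mean of $e(\tr(Z[A,B])/p^r)$ is the probability that $[Z,A]=0$, which is $p^{-2i}$. By Parseval's formula, two independent brackets agree with probability at most:
$$p^{-3r}\sum_{i\geq0}p^{3i}p^{-4i}\leq2p^{-3r}.$$
Restricting to ${\cal A}\times{\cal B}$ multiplies this bound by at most $(\alpha\beta)^{-2}$. We conclude by the Cauchy-Schwarz inequality. \eop

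The next proof follows the scheme of \cite{BG}. It uses the multiplicity argument of Sarnak and Xue, and commutators between congruence layers as in the work of Gamburd-Shahshahani and Dinai.

\begin{Proposition}\label{gap}
Let $\sigma$ be even, with $n\ll\sigma\leq t/10$ and $t\leq n$. Let $\nu$ be a probability measure on $G_t$ whose image in $G_\sigma$ is carried by $U_\sigma$ and gives mass $\la p^{-2\sigma}$ to each point. Let $\rho$ be an irreducible unitary representation of $G_t$ of dimension at least $p^{t/2}$. Then the operator norm of $\rho(\nu)$ is not $\ga1$.
\end{Proposition}
\pf Suppose that it is. Set $\nu_1=\check\nu*\nu$ and $\nu_{i+1}=\nu_i*\nu_i$. Let $J\to\infty$ so slowly that $\|\rho(\nu)\|^{2^{J+1}}\ga1$. By Plancherel's formula, for $i\leq J$:
$$\|\nu_i\|^2\geq p^{-3t}\dim(\rho)\,\|\rho(\nu)\|^{2^{i+1}}\ga p^{-5t/2}.$$
All the $\|\nu_i\|$ lie between $q^{-3/2}$ and $1$, so $\|\nu_{i+1}\|\geq q^{-2/J}\|\nu_i\|$ for some $i\leq J$. We get a $q^{o(1)}$-approximate subgroup $H$ with:
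\begin{equation}\label{small}
|H|\la p^{5t/2},
\end{equation}
and a left translate of $H$ of $\nu_i$-measure $\ga1$. Since $\nu_i$ is an average of left translates of $\nu$, we also have $\nu(xH)\ga1$ for some $x$. The image of $xH$ in $G_\sigma$ therefore contains a set $A\subset U_\sigma$ with $|A|\ga p^{2\sigma}$.

We claim that $|A^{-1}A|\ga p^{3\sigma}$. Write the elements of $A$ as $1+wcc^\perp$, with $c$ in a fixed system of at most $2p^\sigma$ representatives of the projective line. For $v=1+wcc^\perp$ and $v'=1+w'c'c'^\perp$, we have:
$$\tr(v^{-1}v')-2=ww'\det(c,c')^2.$$
This is divisible by $p^{4j}$ for $O(p^{4\sigma-j})$ pairs, if $4j\leq\sigma$. For a suitable $j=o(n)$ these are at most half of the pairs in $A\times A$. Let $z=v^{-1}v'$ come from one of the other pairs. The relation $\tr(vz)=2$ reads:
$$w\,\tr(cc^\perp z)=2-\tr(z).$$
Given $z$ and $c$, it has at most $p^{4j}$ solutions $w$. Thus $z$ comes from at most $2p^{\sigma+4j}$ pairs, which proves the claim.

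Hence the image of $H^2$ in $G_\sigma$ has density $\ga1$. Set $r=\sigma/2$ and $m=\lfloor t/r\rfloor$, and note that $m$ is bounded. The image of $H^2$ in $G_r$ has density $\ga1$. So has the image of $H^4\cap G^{(r)}$ in $G^{(r)}/G^{(2r)}$, as one sees by choosing a popular coset.

For $1\leq j<m$, the map $1+p^{jr}Y\mapsto Y$ identifies $G^{(jr)}/G^{((j+1)r)}$ with $\mathfrak{sl}_2(\Z/p^r)$. The commutator of $1+p^rX$ and $1+p^{jr}Y$ is congruent to $1+p^{(j+1)r}[X,Y]$ modulo $p^{(j+2)r}$. By Lemma \ref{bracket} and induction, there is a bounded $l$ such that $H^l\cap G^{(jr)}$ has image of density $\ga1$ in each of these quotients. Multiplying representatives of the $m$ layers, we obtain:
$$|H|\ga|H^{lm}|\ga p^{3mr}\geq p^{57t/20}.$$
Since $t\gg n$, this contradicts (\ref{small}). \eop

\section{Correlations of Hecke points}

\begin{Lemma}\label{count}
Let $R$ and $m$ be powers of $p$, let $X\geq R^{20}$, and let $M_0\not\equiv0\pmod p$. The number of integer matrices $M\equiv M_0\pmod R$ of determinant $m$, with entries bounded by $X$, is $O_\epsilon(X^{2+\epsilon}R^{-3})$.
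\end{Lemma}
\pf Let $\alpha,\beta,\gamma,\delta$ be the entries. After permuting rows and columns, we have $p\nmid\alpha$ and $\alpha\delta-\beta\gamma=\pm m$. If $|\alpha|<X/R^4$, we choose $\alpha$ and $\delta$ and apply the divisor bound to $\beta\gamma$. This gives $O(X^{2+\epsilon}R^{-4})$ matrices. (If $\beta\gamma=0$ then $\alpha=\pm1$, which gives $O(X)$ matrices.)

Now fix $\alpha$ with $|\alpha|\geq X/R^4$. Then $\beta$ and $\gamma$ run through progressions of length $O(X/R)$ and of difference $R$, which is prime to $\alpha$, and $\beta\gamma\equiv\mp m\pmod\alpha$. Cut each progression into $O(R^3)$ pieces of length at most $|\alpha|$. By completion and Weil's bound for Kloosterman sums, two pieces of lengths $l,l'$ contain $O(ll'/|\alpha|+|\alpha|^{1/2+\epsilon})$ solutions. Summing over the pieces, and over $\alpha$ in its class modulo $R$, we get:
$$\ll\frac{X^2}{R^2}\Big(\frac{R^4}{X}+\frac{\log X}{R}\Big)+R^6X^{3/2+\epsilon}\ll X^{2+\epsilon}R^{-3}.\ \diamondsuit$$

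\begin{Lemma}\label{new}
Let $1\leq j<t\leq n$.\par
\noindent i) The mean of $u_{t,h}$ on each fibre of $P_t\to P_j$ is $\la p^{-(t-j)/2}$ in absolute value.\par
\noindent ii) The irreducible $G_t$-submodules of the orthogonal complement of $L^2(P_j)$ in $L^2(P_t)$ have dimension at least $p^j$.
\end{Lemma}
\pf i) Fix $x\in P_j$, and let $V_r$ be the sum of $u_{j+r,h}$ over the $p^r$ points above $x$. The relation $T_pg=a_pg$ gives $V_{r+1}=a_pV_r-\psi(p)pV_{r-1}$ for $r\geq1$. The roots of $X^2-a_pX+\psi(p)p$ have modulus $\sqrt p$, so $|V_r|\la p^{r/2}$.

ii) The group $G^{(j)}$ is transitive on each fibre, so it acts non-trivially on such a submodule. Let $b=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $b^{p^i}$ generate $G^{(i)}/G^{(i+1)}$ for $j\leq i<t$, so $G^{(j)}$ is the normal closure of $b^{p^j}$. Thus $b$ has an eigenvalue of order at least $p^{j+1}$. Conjugating by diagonal matrices produces at least $(p-1)p^j/2$ distinct eigenvalues. \eop

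The next lemma turns one large correlation into many, at a lower level.

\begin{Lemma}\label{zoom}
Let $1\leq s<t\leq n$, $\|h\|\la1$ and $k\in\GL_2(\Z_p)$. Let $S$ be a union of fibres of $P_t\to P_1$, and suppose that:
$$|\langle k\,u_{t,h},1_S\,u_{t,h}\rangle|\ga1.$$
For each $x\in P_s$, choose a matrix $M_x$ of $x$ with $\|M_xh\|$ minimal, and set:
$$k_x=M_x\,k\,M_{xk}^{-1}\in\GL_2(\Z_p).$$
There exist $X\subset P_s$ with $|X|\ga p^s$, a matrix $h'$ with $\|h'\|\la1$, and a function $w$ on $P_{t-s}$ with $|w|\leq1$, such that for all $x\in X$ the entries of $M_x$ and $M_{xk}$ are $\la p^{s/2}$ in absolute value, and:
$${\rm Re}\,\langle k_x\,u_{t-s,h'},w\rangle\ga1.$$
\end{Lemma}
\pf The lattices attached to the points of $P_t$ above $x$ are the $\Lambda_zM_x$, where $z$ runs through:
$$S_x=\{z\in P_{t-s}\mid zM_x\not\equiv0\ ({\rm mod}\ p)\}.$$
The element $k$ sends the point with lattice $\Lambda_zM_x$ to the point with lattice $\Lambda_{zk_x}M_{xk}$. Hence the given scalar product is the mean over $x\in P_s$ of $(1+1/p)1_S(x)c_x$, where:
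$$c_x=\langle k_x\,u_{t-s,M_{xk}h},\ 1_{S_x}u_{t-s,M_xh}\rangle.$$
Since $|c_x|\la1$, we have $|c_x|\ga1$ on a set of density $\ga1$.

Let $L\geq1$. If the lattice $\Lambda_xh$, rescaled to covolume one, has no non-zero vector shorter than $1/L$, then a reduced basis gives $\|M_xh\|\ll N^{O(1)}L$. Otherwise $\Lambda_x$ contains a vector $v\neq0$ of length $O(R)$, where $R=\|h\|p^{s/2}/L$. There are $O(R^2p^{-2j})$ such vectors exactly divisible by $p^j$, and each lies in $\Lambda_x$ for a proportion at most $p^{j-s}$ of the $x$. So the second case has density $O(\|h\|^2/L^2)$. With a suitable $L\la1$, we keep a set of density $\ga1$ on which also $\|M_xh\|\la1$ and $\|M_{xk}h\|\la1$. This gives the bound for the entries.

Rescale $M_xh$ and $M_{xk}h$ to determinant one. For $\tau<1$, the region in which they lie can be cut into $\la\tau^{-O(1)}$ cells of diameter $\tau$ for a left invariant metric. When $h'$ moves in a cell, $u_{t-s,h'}$ varies by $\la\tau$ at every point. Choose $\tau\ga1$ so that the resulting errors are small compared with $|c_x|$. There are only $p+1$ possible sets $S_x$. By the pigeonhole principle we may fix the two cells, the set $S_x$, and the quadrant containing $c_x$. We take $h'$ in the cell of $M_{xk}h$, and for $w$ a suitable multiple of one of the functions $1_{S_x}u_{t-s,M_xh}$. \eop

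\begin{Theorem}\label{mixing}
Let $0<\kappa<1$. There exist $\delta>0$ and $n_0$, depending only on $\kappa$, such that for all $g$, all primes $p>\max(N,3)$ and all $n\geq n_0$:
$$|C(\eta,y)|\leq q^{-\delta}\quad\mbox{whenever}\quad\hgt(\eta)>q^\kappa\quad\mbox{and}\quad q^{-\delta}\leq qy\leq q^\delta.$$
\end{Theorem}
\pf Otherwise there is a sequence with $n\to\infty$, $\hgt(\eta)>q^\kappa$, $qy=q^{o(1)}$ and $|C(\eta,y)|\ga1$.

\medskip\noindent{\sl Step 1: a large correlation near the identity.}
Set $s=\lfloor\kappa n/4\rfloor$. Apply Lemma \ref{zoom} with $t=n$, $k={\rm diag}(1,\eta)$, $h={\rm diag}(qy,1)$ and $S=\{(1:a)\}$. Write $u=u_{n-s,h'}$. All the $k_x$ have determinant $\eta$. So there is $X'\subset X$ with $|X'|\ga p^{s/4}$ on which $k_x$ is constant modulo $p^{\lfloor s/4\rfloor}$. The vector $\sum_{x\in X'}k_xu$ has norm $\ga|X'|$. Expanding its square, we find $\ga|X'|^2$ pairs $(x,z)\in X'\times X'$ such that:
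\begin{equation}\label{auto}
|\langle k_z^{-1}k_xu,u\rangle|\ga1.
\end{equation}

Suppose that $k_x\equiv k_z\pmod{p^{n-2s}}$. Set $A=\adj(M_z)M_x$ and $A'=\adj(M_{zk})M_{xk}$. These are integer matrices with entries $\la p^s$, and $Ak\equiv kA'\pmod{p^{n-2s}}$. In particular:
$$p^{2s}A'_{12}\equiv\eta\,p^{2s}A_{12},\qquad p^{2s}A_{21}\equiv\eta\,p^{2s}A'_{21}\pmod q.$$
The four integers involved are $\la q^{3\kappa/4}$, so they vanish. Thus $A$ is diagonal, of determinant $p^{2s}$, and $z$ determines $x$ up to $O(s)$ possibilities.

It follows that some pair satisfies (\ref{auto}) and $k_x\not\equiv k_z\pmod{p^{n-2s}}$. For this pair, write:
$$k^*=k_z^{-1}k_x=1+p^d\xi\in\SL_2(\Z_p),\qquad\xi\not\equiv0\pmod p.$$
Then $\lfloor s/4\rfloor\leq d<n-2s$. Since $\tr\,\xi\equiv0\pmod p$, the matrix $\xi$ is not scalar modulo $p$.

\medskip\noindent{\sl Step 2: many unipotent correlations.}
Apply Lemma \ref{zoom} to (\ref{auto}), with $k^*$ in place of $k$ and $d$ in place of $s$. We keep the letters $X,M_x,k_x,w$ for the new objects. Set $t=n-s-d>s$. We get a function $u'=u_{t,h''}$ such that:
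\begin{equation}\label{large}
{\rm Re}\,\langle k_xu',w\rangle\ga1\qquad(x\in X).
\end{equation}
As $k^*$ acts trivially on $P_d$, we have:
$$k_x=M_xk^*M_x^{-1}=1+M_x\,\xi\,\adj(M_x).$$
Let $\nu$ be the law of $k_x$ in $G_t$, for $x$ uniform in $X$. Set $\sigma=2\lfloor s/800\rfloor$, so that $n\ll\sigma\leq\min(d/40,t/10)$.

Represent $x$ modulo $p^\sigma$ by a row $(x_1,x_2)$ with one coordinate equal to $1$. Modulo $p^\sigma$ we have $M_x\equiv c\,(x_1,x_2)$ for a column $c\not\equiv0\pmod p$, and then $\adj(M_x)\equiv\binom{-x_2}{x_1}c^\perp$. Therefore:
$$k_x\equiv1+Q(x)\,cc^\perp\pmod{p^\sigma},$$
where $Q(x)=\xi_{12}x_1^2+(\xi_{22}-\xi_{11})x_1x_2-\xi_{21}x_2^2$. In particular the image of $\nu$ is carried by $U_\sigma$.

The form $Q$ is non-zero modulo $p$, so $p^j$ divides $Q(x)$ on a set of density $O(p^{-j/2})$. We remove this set from $X$, with $j=o(n)$ chosen so that at least half of $X$ remains, and we redefine $\nu$ accordingly. Fix the class of $k_x$ modulo $p^\sigma$. There are at most $2p^\sigma$ choices for $(x_1,x_2)$. Each determines $cc^\perp$, hence $\pm c$, modulo $p^{\sigma-j}$. So $M_x$ lies in one of $\la p^\sigma$ classes modulo $p^\sigma$. By Lemma \ref{count}, each class contains $\la p^{d-3\sigma}$ of the matrices $M_x$. Since $|X|\ga p^d$, each point of $G_\sigma$ has mass $\la p^{-2\sigma}$.

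\medskip\noindent{\sl Step 3: conclusion.}
By Lemma \ref{new} i), the projection of $u'$ on $L^2(P_{\lceil t/2\rceil})$ has norm $\la p^{-t/4}$. By (\ref{large}), the measure $\nu$ must act with norm $\ga1$ on the orthogonal complement, hence on one of its irreducible submodules. By Lemma \ref{new} ii), this contradicts Proposition \ref{gap}. \eop

\section{$p$-adic L-functions}

From now on $g$ and $n$ are fixed and $p\to\infty$. Implied constants and terms $o(1)$ may depend on $g$, $n$ and $\epsilon$. Let $\chi$ be a complex character of $\mu_{p-1}$, viewed also as a Dirichlet character modulo $p$. All estimates are uniform in $\chi$. We write ${\bf E}$ for the mean over $a\in(\Z/q)^*$, and we set:
$$I(x)=2\pi\int_0^\infty g(x+iy)\,dy,\qquad J(a)=\sum_{\eta\in\mu_{p-1}}\chi(\eta)I(\eta a/q).$$
Let $a^*\equiv-(Na)^{-1}\pmod q$. Cutting the integral at any $y>0$ and applying the Fricke involution gives the usual formula:
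\begin{equation}\label{afe}
I(a/q)=\sum_{m\geq1}\frac{a_m}{m}e^{-2\pi my}e\Big(\frac{ma}{q}\Big)+c\sum_{m\geq1}\frac{\overline{a_m}}{m}e^{-2\pi m/(Nq^2y)}e\Big(\frac{ma^*}{q}\Big),
\end{equation}
where $|c|=1$ and $c$ does not depend on $a$ (see \cite{PT}, formula (4)).

\begin{Lemma}\label{few}
Let $\epsilon>0$. There exists $\kappa>0$, depending only on $\epsilon$, such that at most $O(p^\epsilon)$ elements $\eta\in\mu_{p-1}$ satisfy $\hgt(\eta)\leq q^\kappa$.
\end{Lemma}
\pf Take an integer $k\geq2/\epsilon$ and set $\kappa=1/(8k)$. Each such $\eta$ is congruent modulo $p^{\lceil n/2\rceil}$ to a fraction whose numerator and denominator are prime to $p$ and bounded by $q^\kappa$. Distinct $\eta$ give distinct fractions. Changing $\eta$ into $-\eta$ if necessary, it suffices to bound the set ${\cal A}$ of the positive ones.

Two products of $k$ elements of ${\cal A}$ which are congruent modulo $p^{\lceil n/2\rceil}$ are equal. So there are fewer than $p$ such products. By \cite{BKS}, two sets of positive fractions with numerators and denominators at most $Q$ satisfy $|{\cal A}_1{\cal A}_2|\geq|{\cal A}_1||{\cal A}_2|Q^{-o(1)}$ as $Q\to\infty$. Hence $|{\cal A}|^k\leq p^{1+o(1)}$. \eop

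Fix $0<\epsilon<1/8$. Let $\kappa$ be given by Lemma \ref{few}, and let $\delta,n_0$ be given by Theorem \ref{mixing}. Set:
$$n_1(\epsilon)=\lceil\max(n_0,\,2/\delta,\,5/\kappa,\,12)\rceil.$$
This integer does not depend on $g$. We suppose that $n\geq n_1(\epsilon)$.

\begin{Proposition}\label{second}
We have ${\bf E}|J(a)|^2\ll p^{1+2\epsilon}$.
\end{Proposition}
\pf Take $y_0=1/(q\sqrt N)$ in (\ref{afe}). The map $a\mapsto a^*$ permutes the units, and $(\eta a)^*=\eta^{-1}a^*$. So the second term is treated like the first, with $g$ and $\chi$ replaced by their conjugates. The first term is $2\pi\int_{y_0}^\infty F_y(a)\,dy/y$, and the range $y>p$ is negligible. Furthermore:
$${\bf E}\Big|\sum_\eta\chi(\eta)F_y(\eta a)\Big|^2\leq p\sum_\eta|C(\eta,y)|.$$
By Minkowski's inequality, it suffices to prove that $\sum_\eta|C(\eta,y)|\ll p^\epsilon$ for $y_0\leq y\leq p$.

Since $F_y$ is bounded, the $\eta$ with $\hgt(\eta)\leq q^\kappa$ contribute $O(p^\epsilon)$. Let $\hgt(\eta)>q^\kappa$. If $qy\leq q^\delta$, Theorem \ref{mixing} gives $|C(\eta,y)|\leq p^{-2}$. If $qy>q^\delta$, we use:
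$$C(\eta,y)=y^2\sum_{m'\equiv\eta m\ ({\rm mod}\ q)}a_m\overline{a_{m'}}\,e^{-2\pi(m+m')y}.$$
The pairs $(m,m')$ lie in a lattice of index $q$, which has $O(Y^2/q+Y/\hgt(\eta))$ non-zero points in $[0,Y]^2$. Thus:
$$|C(\eta,y)|\leq p^{o(1)}\Big(\frac1{qy}+\frac1{\hgt(\eta)}\Big)\leq p^{-2+o(1)}.\ \diamondsuit$$

For the lower bound we use a mollifier, as in \cite{CH}.

\begin{Lemma}\label{first}
There exists $b\in(\Z/q)^*$ with $|{\bf E}\,J(a)e(-ba/q)|\gg p^{-2\epsilon}$.
\end{Lemma}
\pf Set $r(l)={\bf E}\,e(la/q)$. This equals $1$ if $q\mid l$, equals $-1/(p-1)$ if $v_p(l)=n-1$, and vanishes otherwise. Let $b$ be a unit, and take $y=q^{-3/2}$ in (\ref{afe}). We claim that:
$${\bf E}\,I(a/q)e(-ba/q)=\sum_{m\leq p^4}\frac{a_m}{m}\,r(m-b)+O(p^{-2+o(1)}).$$
Indeed, the terms $m>p^4$ of the first sum in (\ref{afe}) contribute only when $m\equiv b\pmod{q/p}$, and they give $O(p^{o(1)}(p^{-2}+pq^{-1/4}))$. The second sum produces Kloosterman sums bounded by $2\sqrt q$, and it gives $O(q^{-1/4+o(1)})$. As $n\geq12$, the claim holds.

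Now replace $b$ by $b/\eta$, multiply by $\chi(\eta)$, and sum over $\eta$. The terms with $r=-1/(p-1)$ involve fewer than $p$ values of $m$, all distinct. We get:
$${\bf E}\,J(a)e(-ba/q)=\chi(b)A(b)+O(p^{-1/2+o(1)}),$$
where $A(b)$ is the sum of $\overline\chi(m)a_m/m$ over the $m\leq p^4$ lying in $b\mu_{p-1}$ modulo $q$.

Let $(w_l)$ be the inverse of $(\overline\chi(m)a_m/m)$ for Dirichlet convolution, so that $|w_l|\leq d(l)/\sqrt l$. Set $Z=p^{3\epsilon}$. Then:
$$\sum_{l\leq Z}w_lA(l^{-1})=\sum_jc_j,$$
where $j\leq p^5$ runs through the positive integers lying in $\mu_{p-1}$ modulo $q$. Here $c_1=1$, $c_j=0$ for $1<j\leq Z$, and $|c_j|\leq p^{o(1)}j^{-1/2}$. Since $p^5\leq q^\kappa$, Lemma \ref{few} leaves $O(p^\epsilon)$ values of $j$, so the sum is $1+o(1)$. Finally $\sum_{l\leq Z}|w_l|\leq p^{3\epsilon/2+o(1)}$, so one of the $|A(l^{-1})|$ is $\gg p^{-2\epsilon}$. \eop

We recall the construction of the power series (see \cite{MTT}, \cite{POL}, and \cite{PT}, paragraph 3). Let $K$ be the field generated by the $a_m$. By results of Manin and Shimura, there are periods $\Omega^\pm$ such that $(I(x)\pm I(-x))/(2\Omega^\pm)$ is an integer of $K$ for all $x\in\Q$. The periods of the conjugate forms can be chosen to give the conjugate integers. We fix all these periods independently of $p$.

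Set $B=K(\chi)$, which is unramified at $p$ for large $p$, and set $\Omega=\Omega^{\chi(-1)}$. Then $J(a)/\Omega\in O_B$. With $\omega_j=(1+T)^{p^j}-1$, let:
$$\Theta_n=\Omega^{-1}\sum_{i=0}^{p^{n-1}-1}J((1+p)^i)(1+T)^i.$$
Let $v\mid p$ be a place of $B$, of degree $f_v$, with $v(p)=1$. If $v$ is ordinary, i.e. $v(a_p)=0$, let $\alpha$ be the unit root of $X^2-a_pX+\psi(p)p$. The series $L_v\in O_{B_v}[[T]]$ of the $p$-adic L-function satisfies:
$$L_v\equiv\alpha^{-n}\Big(\Theta_n-\frac{\psi(p)}{\alpha}\,\frac{\omega_{n-1}}{\omega_{n-2}}\,\Theta_{n-1}\Big)\pmod{\omega_{n-1}}.$$
If $a_p=0$, there are two signed series at every $v\mid p$, one for each parity of $n$, and $\Theta_n$ is a multiple of the corresponding one modulo $\omega_{n-1}$. We again write $L_v$ for it. In both cases:
\begin{equation}\label{ideal}
\omega_{n-2}\Theta_n\in(L_v,\omega_{n-1}).
\end{equation}

\begin{Theorem}\label{orbit}
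Let $\epsilon>0$. There exists $C$, depending only on $\epsilon$, with the following property. For every newform $g$ of weight two, all sufficiently large $p$, and all $\chi$:
$$\frac1{[B:\Q]}\sum_vf_v\big(\mu(L_v)+1_{\lambda(L_v)\geq p^C}\big)\leq\frac34+8\epsilon,$$
where $v$ runs through the ordinary places above $p$. If $a_p=0$, the same holds for each sign, with $v$ running through all the places above $p$.
\end{Theorem}
\pf We may suppose that $\epsilon<1/8$. Set $C=n_1(\epsilon)$, and take $n=C$ or $C+1$, according to the sign when $a_p=0$. For $a\in(\Z/q)^*$ and $j\in\Z/p$, set:
$$D(a,j)=\Omega^{-1}\big(J(a)-J(a+jq/p)\big)\in O_B.$$
We view $D$ as a random variable, with $(a,j)$ uniform. Let $\pi$ be the probability that $D\neq0$. Proposition \ref{second}, applied to the conjugates of $(g,\chi)$, gives:
\begin{equation}\label{conj}
\|\iota D\|_2^2\ll p^{1+2\epsilon}
\end{equation}
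for each embedding $\iota:B\to\mathbb C$.

Take $b$ as in Lemma \ref{first}, and set $W(a)=\sum_\eta\chi(\eta)e(\eta ba/q)$. The mean of $W$ on each class modulo $q/p$ is zero, and $J(\eta a)=\overline\chi(\eta)J(a)$. Thus:
$$|\langle D,W\rangle|=|\Omega|^{-1}(p-1)\,|{\bf E}\,J(a)e(-ba/q)|\gg p^{1-2\epsilon}.$$
By the fourth moment bound of Heath-Brown and Konyagin for Heilbronn's sum (\cite{HBK}), the congruence $\eta_1+\eta_2\equiv\eta_3+\eta_4\pmod{p^2}$ has $O(p^{5/2})$ solutions in $\mu_{p-1}$. Hence $\|W\|_4\ll p^{5/8}$. H\"older's inequality $|\langle D,W\rangle|\leq\|D\|_2\|W\|_4\,\pi^{1/4}$ now gives:
$$\pi\gg p^{-1/2-12\epsilon}.$$

By (\ref{conj}), there is a non-zero value $D_0$ of $D$ for which the mean of $|\iota D_0|^2$ over $\iota$ is $O(p^{3/2+14\epsilon})$. As in \cite{PT}, we take the norm of $D_0$ and compare the arithmetic and geometric means. For large $p$, we get:
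$$\frac1{[B:\Q]}\sum_{v\mid p}f_v\,v(D_0)\leq\frac34+8\epsilon.$$

Up to a root of unity, $D_0$ is a sum of coefficients of $\omega_{n-2}\Theta_n$ modulo $\omega_{n-1}$, in the basis $(1+T)^i$. By (\ref{ideal}), we get $L_v\neq0$ and $v(D_0)\geq\mu(L_v)$. If $\lambda(L_v)\geq p^{n-1}$, then $p^{-\mu(L_v)}L_v\in(p,\omega_{n-1})$, and so $v(D_0)\geq\mu(L_v)+1$. Since $n-1\leq C$, this proves the theorem. \eop

In \cite{PT}, the corresponding bound, uniform in $\chi$, is $0.883\ldots$ (or $0.789\ldots$ with complex multiplication), with $\exp(p^b)$ in place of $p^C$.

\begin{Corollary}\label{main}
There is an absolute constant $C$ such that the following holds for every elliptic curve $E/\Q$ and all sufficiently large $p$.\par
\noindent i) If $p$ is ordinary, the $p$-adic L-function of $E$ over the cyclotomic $\Z_p$-extension of $\Q$ satisfies:
$$\mu=0\quad\mbox{and}\quad\lambda<p^C.$$
If $p$ is supersingular, both signed $p$-adic L-functions do.\par
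\noindent ii) The same holds for the dual of the Selmer group of $E$ over this extension, respectively for the duals of the two signed Selmer groups.
\end{Corollary}
\pf i) Apply Theorem \ref{orbit} to the newform of $E$, with $\chi=1$ and $\epsilon=1/40$. Then $B=\Q$, and the left side is an integer smaller than $1$. Recall that $a_p=0$ at a supersingular prime $p\geq5$.

ii) The ratio of $\Omega^+$ to the N\'eron period is a fixed rational number, hence a unit for large $p$. If $E$ has no complex multiplication, its $p$-adic Galois representation is surjective for large $p$, by Serre's theorem. The dual Selmer groups are then torsion, and their characteristic series divide the $p$-adic L-functions in $\Z_p[[T]]$ (\cite{KA}, Theorem 17.4, and \cite{KO}). With complex multiplication, the same follows from the main conjectures proved in \cite{RU} and \cite{PR}. \eop

\section{Other results}

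\begin{Corollary}
Let $C$ be as in Corollary \ref{main}. Let $g$ be a newform of weight two and let $p$ be sufficiently large. Suppose that the maximal real subfield of $B$ has only one place above $p$. Then $\mu(L_v)=0$ and $\lambda(L_v)<p^C$ at every ordinary place. If $a_p=0$, this holds at every place above $p$, for both signs.
\end{Corollary}
\pf For large $p$, the functional equation shows that the invariants at $v$ and at the complex conjugate of $v$ agree (\cite{PT}, remark after Lemma 6). The left side in Theorem \ref{orbit} is therefore again an integer. \eop

This applies, for instance, to the twists of an elliptic curve by Dirichlet characters of order $3$, $4$ or $6$, with $\chi=1$.

Proposition \ref{second} also bounds the complex central values on average over the wild characters.

\begin{Theorem}
Let $0<\epsilon<1/8$ and fix $n\geq n_1(\epsilon)$. As $p\to\infty$, we have, uniformly in $\chi$:
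$$\frac1{p^{n-1}}\sum_\xi|L(g,\overline{\chi\xi},1)|^2\ll p^{2\epsilon},$$
where $\xi$ runs through the Dirichlet characters of conductor $p^n$ and of $p$-power order.
\end{Theorem}
\pf Let $a$ run through the $p^{n-1}$ classes modulo $q$ which are $1$ modulo $p$. Birch's formula reads:
$$\sum_a\xi(a)J(a)=\tau(\chi\xi)\,L(g,\overline{\chi\xi},1),$$
where the Gauss sum has modulus $\sqrt q$. Since $|J|$ is invariant under $\mu_{p-1}$, Parseval's formula gives:
$$q\sum_\xi|L(g,\overline{\chi\xi},1)|^2\leq p^{2n-2}\,{\bf E}|J(a)|^2.$$
We conclude by Proposition \ref{second}. \eop

\end{document}
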